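\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper, hmargin={2.7cm,2.7cm},vmargin={3.3cm,2.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\GL}{\mathrm{GL}_n(\R)}
\newcommand{\SL}{\mathrm{SL}_n(\R)}
\newcommand{\Sp}{\mathrm{Sp}_{2d}(\R)}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\press}{\mathscr{P}}
\newcommand{\prof}{\mathscr{F}}
\newcommand{\NR}{\mathcal{N}_R}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
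\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\diag}{diag}

\title[Random products of convolution-dominated operators]
{On random products of \\ convolution-dominated operators and decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B35, 42B20, 42C15, 47B38, 60B20, 52C10}

\begin{document}

\begin{abstract}
We determine the optimal exponential growth rate, in $p$-th mean on $L^p$ with $p \geq 2$,
of products of $L^2$-contractions that are convolution-dominated along independent random
matrices. For every compactly supported law on $\GL$, this rate is attained by functions
concentrated near a linear subspace. The main tool is a multiscale norm, defined through
mutual information, in which convolution-dominated contractions are almost contractive.
It follows that randomly rotated metaplectic operators are bounded in mean on $M^p(\R^d)$,
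up to a subpolynomial factor, in the sharp range $2 \leq p \leq 2d+4$. We also obtain the
sharp $\ell^p$ decoupling exponent of every homogeneous self-similar measure on the space of
quadratic forms, and the sharp exponent for the number of simplices of volume about one
spanned by a separated set.
\end{abstract}

\maketitle

\section{Introduction}

A basic example of a reproducing formula is the expansion into Gaussian wave packets.
Let $\varphi(y) = 2^{d/4} e^{-\pi |y|^2}$, and let
$\pi(z) f(y) = e^{2\pi i \xi \cdot y} f(y-x)$ for $z = (x,\xi) \in \R^{2d}$. Then
\[
  f = \int_{\R^{2d}} Vf(z) \, \pi(z)\varphi \, dz,
  \qquad Vf(z) := \langle f, \pi(z)\varphi \rangle,
  \qquad f \in L^2(\R^d).
\]
The associated coorbit spaces are the \emph{modulation spaces} $M^p(\R^d)$, with norm
$\|f\|_{M^p} = \|Vf\|_{L^p}$; see \cite{Gro}. An operator that maps wave packets to
\emph{molecules} has a phase-space kernel with $|K(z,z')| \leq \Phi(z-z')$ for an integrable
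envelope $\Phi$. Such \emph{convolution-dominated} operators are bounded on all $L^p$.
Moreover, their spectrum does not depend on $p$ \cite{Kur,Sjo}. In particular, the powers of
a convolution-dominated $L^2$-contraction grow subexponentially on every $L^p$.

This spectral invariance is tied to slow volume growth. It fails on the affine group, and
Omland \cite{Oml} recently proved that it fails on every finitely generated group that is not
virtually nilpotent. In their construction of dual molecules, Romero, van Velthoven and
Voigtlaender \cite{RVV} use a substitute that holds on general groups and for all $p$ at once,
but only for operators close to the identity. Far from the identity, the natural question is
a quantitative one: for which $p$, and at what exponential cost, do $L^2$ bounds control
$L^p$ bounds?

Exponential growth appears as soon as the wave packets may change shape. For $g \in \Sp$, the
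\emph{metaplectic operator} $U_g$ is unitary, and its phase-space kernel is concentrated near
the graph of $g$. Operators with this property form an algebra, which contains the propagators
of quadratic Hamiltonians with rough potentials \cite{CGNR}.
If $\sigma_1, \dots, \sigma_d \geq 1$ are the largest singular values of $g$, then
\begin{equation}\label{eq:worst}
  \|U_g\|_{M^p \to M^p} \asymp (\sigma_1 \cdots \sigma_d)^{1/2 - 1/p},
  \qquad p \geq 2;
\end{equation}
see \cite{CNT,FS}. So the powers of a hyperbolic $U_g$ grow exponentially for every $p > 2$.

When $g$ is random, a fixed function need not be close to extremal for many $g$. Estimates of
envelopes cannot detect this, because the envelope of $U_g$ is equally large in every direction.
The gain is known for some special families of $g$, where it is a deep fact. For example, for
the free Schr\"odinger evolution at a uniformly distributed time, it is a form of the
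Bourgain--Demeter decoupling theorem \cite{BD,Sch1}. In this article we determine the gain for
every compactly supported random walk, with no algebraic structure, smoothness or non-degeneracy
assumed. The answer is that the only obstructions are linear subspaces.

\subsection{Main results}

Throughout, $2 \leq p < \infty$, and we write
\[
  q := p/2, \qquad s := p/2 - 1.
\]
Let $\mu$ be a compactly supported probability measure on $\GL$. Let $g_1, g_2, \dots$ be
independent with law $\mu$, and let $S_m := g_m \cdots g_1$, which has law $\mu^{*m}$.
For a subspace $E \subset \R^n$, let $J_E(g)$ be the factor by which $g$ multiplies the
$(\dim E)$-dimensional volume on $E$, with $J_{\{0\}} = 1$. The \emph{pressure} of $\mu$ is
\begin{equation}\label{eq:pressure}
  \press(\mu,s) := \lim_{m \to \infty} \frac1m \log \, \sup_{E} \, \E \, J_E(S_m)^{-s}
  \in [0,\infty).
\end{equation}
The limit exists because $J_E(hg) = J_{gE}(h) J_E(g)$. It depends only on the action of the
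walk on the Grassmannians of $\R^n$.

\subsubsection{Convolution-dominated operators}

Let $\W(\R^n)$ be the amalgam space of continuous functions whose suprema over the unit cubes
are summable. An integral operator on $\R^n$ is \emph{dominated along $g \in \GL$ with
envelope $\Phi$} if its kernel satisfies
\[
  |K(x,y)| \leq \Phi(x - gy), \qquad x,y \in \R^n .
\]

\begin{theorem}\label{thm:main}
Let $\Phi \in \W(\R^n)$ and $\eps > 0$. There is $C = C(\mu,\Phi,p,\eps)$ with the following
property. For each $i$, let $T_i$ be a contraction on $L^2(\R^n)$ that is dominated along $g_i$
with envelope $\Phi$, and whose kernel depends measurably on $g_1, \dots, g_i$. Then
\begin{equation}\label{eq:main}
  \E \, \| T_m \cdots T_1 u \|_{L^p}^p
  \leq C \, e^{m (\press(\mu,s) + \eps)} \, \|u\|_{L^p}^p
  \qquad \text{for all} \quad u \in L^p(\R^n), \ m \geq 1 .
\end{equation}
For every $\mu$ and $p$, there are $\Phi$ and $T_i$ for which $\press(\mu,s)+\eps$ cannot be
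replaced by any number smaller than $\press(\mu,s)$.
\end{theorem}

For $\mu = \delta_{\Id}$ this is the subexponential growth recalled above. But the pressure also
vanishes for many hyperbolic walks. For instance, it vanishes for $2 \leq p \leq 2n+2$ whenever
$\mu$ is a right $\SO(n)$-invariant measure on $\SL$; see Section~\ref{sub:rot}.

\subsubsection{Metaplectic operators}

For a compactly supported probability measure $\sigma$ on $\Sp$, let $A_p(\sigma)$ be the least
constant such that
\[
  \int \|U_g f\|_{M^p}^p \, d\sigma(g) \leq A_p(\sigma) \, \|f\|_{M^p}^p
  \qquad \text{for all} \quad f \in M^p(\R^d).
\]

\begin{theorem}\label{thm:meta}
For every compactly supported probability measure $\mu$ on $\Sp$,
\[
  \lim_{m \to \infty} \frac1m \log A_p(\mu^{*m}) = \press(\mu,s).
\]
\end{theorem}

One consequence is that a single random rotation removes the loss \eqref{eq:worst} in a range
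of exponents that grows with the dimension.

\begin{theorem}\label{thm:rot}
Let $K = \Sp \cap \SO(2d)$, with Haar probability measure $dk$. If $2 \leq p \leq 2d+4$, then
for every $\eps > 0$,
\[
  \int_K \|U_{gk} f\|_{M^p}^p \, dk \leq C_\eps \, \|g\|^{\eps} \, \|f\|_{M^p}^p
  \qquad \text{for all} \quad g \in \Sp, \ f \in M^p(\R^d).
\]
This statement is false for every $p > 2d+4$.
\end{theorem}

\subsubsection{Decoupling}

For a real symmetric $d \times d$ matrix $Q$, put
\[
  \mathcal{E} f(x,Q) := \int_{\R^d} f(y) \, e^{\pi i \, Qy \cdot y - 2\pi i \, x \cdot y} \, dy .
\]
Given a compactly supported probability measure $\sigma$ on such matrices, let $\Dec_p(\sigma,N)$
be the least constant such that
\begin{equation}\label{eq:dec}
  \iint \Big| \sum_{j \in \Z^d \cap [-N,N]^d} \mathcal{E} f_j(x,Q) \Big|^p \, dx \, d\sigma(Q)
  \leq \Dec_p(\sigma,N) \sum_j \|\widehat{f_j}\|_{L^p}^p
\end{equation}
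for all smooth $f_j$ supported in $j + [-1,1]^d$. If $\sigma$ is uniform on a parallelepiped in a
linear space of matrices, this is the $\ell^p L^p$ decoupling problem for a quadratic manifold.
It was solved in \cite{BD} for the paraboloid, and by Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}
in general. The next theorem covers these measures and all other homogeneous self-similar
measures, with arbitrary weights and overlaps.

\begin{theorem}\label{thm:dec}
Let $b > 1$, let $Q_1, Q_2, \dots$ be independent, identically distributed, bounded symmetric
matrices, and let $\sigma$ be the law of $\sum_{i \geq 1} b^{2-2i} Q_i$. Let $\mu$ be the law of
$\big(\begin{smallmatrix} b^{-1}\Id & 0 \\ b Q_1 & b \, \Id \end{smallmatrix}\big) \in \Sp$. Then
\[
  \lim_{N \to \infty} \frac{\log \Dec_p(\sigma,N)}{\log N}
  = d \Big(\frac p2 - 1\Big) + \frac{\press(\mu,s)}{\log b}.
\]
\end{theorem}

\subsubsection{Separated sets}

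The method also applies to point sets. Below, $\Box$ runs through the cubes $j + [0,1)^n$ with
$j \in \Z^n$.

\begin{theorem}\label{thm:points}
Let $n \geq 2$ and $\eps > 0$. There is $C = C(n,\eps)$ such that the following hold for every
finite set $\Lambda \subset \R^n$ whose points have mutual distances at least $1$.
\begin{enumerate}[label=(\roman*)]
\item For all $g \in \SL$,
\[
  \int_{\SO(n)} \sum_{\Box} \#(gk\Lambda \cap \Box)^{n+1} \, dk \leq C \, \|g\|^\eps \, \#\Lambda .
\]
\item For $r \geq 2$, the number of $(x_0, \dots, x_n) \in \Lambda^{n+1}$ with
$\max_i |x_i - x_0| \leq r$ and $1 \leq |\det(x_1 - x_0, \dots, x_n - x_0)| \leq 2$
is at most $C \, r^{n^2 - n + \eps} \, \#\Lambda$.
\end{enumerate}
\end{theorem}

The exponent $n^2 - n$ is attained by the integer points of a large ball \cite{DRS}. In particular,
$N$ separated points in a ball of volume $\asymp N$ span $O(N^{n+\eps})$ simplices of volume
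$1/n!$. This is the sharp exponent in the well-spaced case of the unit-volume problem of
Erd\H{o}s and Purdy. See \cite{DT,GGIP} for earlier bounds, for arbitrary sets and for sets with
a spacing condition.

\subsection{Technical overview and related work}

\subsubsection{A multiscale norm}

The $\ell^q$ norm of the masses $\nu(\Box)$ of a measure $\nu$ has a variational description in
terms of entropy at the unit scale. We replace this entropy by its average over a long range of
scales, and obtain an equivalent norm $\NR$. Moving mass by a bounded distance hardly changes
$\NR$. Hence a convolution-dominated contraction hardly increases $\NR(|u|^2)$, and only the
linear maps remain to be studied. This step uses conjugation by a slowly varying weight, in the
spirit of Sj\"ostrand's argument \cite{Sjo}. As in \cite{RVV}, the parameters depend on the whole
envelope and not only on its norm.

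\subsubsection{Submodularity}

The effect of a linear map on $\NR$ is governed by a homogeneous submodular function of a positive
definite matrix, which we call a profile. Along a Lyapunov regular sequence of matrices, a profile
is bounded below by a convex combination of the functions $\log J_E$. The subspaces $E$ come from
a Harder--Narasimhan filtration.

These ingredients have precedents. Averages of entropy over scales are central in \cite{HS}.
Submodular inequalities are applied to random walks in \cite{BHZ}, and filtrations of submodular
functions on Grassmannians are developed in \cite{BdS}. The reduction to subspaces parallels the
finiteness criterion for Brascamp--Lieb inequalities \cite{BCCT}. The norm $\NR$ plays, for
arbitrary measures, the role that the functions of \cite{EMM,EM} play for lattices, where moment
bounds like Theorem~\ref{thm:points}(i) originate. The planar case of Theorem~\ref{thm:points}
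is essentially known from the incidence estimates of Guth, Solomon and Wang \cite{GSW}.

\subsubsection{Decoupling}

The link between decoupling and modulation spaces is due to Schippa \cite{Sch1}, who recently
also obtained decoupling inequalities for the parabola with fractal weights \cite{Sch2}.
For $g = \diag(t^{-1}\Id, t\,\Id)$, Theorem~\ref{thm:rot} corresponds to decoupling for the system
of all quadratic monomials \cite{GZ}. Oliveira and Ramos \cite{OR} have given an elementary proof
of $\ell^2$ decoupling for the paraboloid in $\R^3$ that uses entropy inequalities.

We use no decoupling theorem and no Kakeya or Brascamp--Lieb inequality.
Example~\ref{ex:parab} recovers the $\ell^p$ theorem for the paraboloid in all dimensions.
On the other hand, we do not treat $\ell^2$ decoupling, phases of higher degree, or the removal
of the $\eps$-loss. Also, our exponent is the limit \eqref{eq:pressure}, whereas \cite{GOZZ}
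gives a closed formula in the case considered there.

\subsection{Structure of the article}

Section~\ref{sec:prelim} recalls facts on entropy and introduces profiles.
Section~\ref{sec:norm} constructs the multiscale norm, and Section~\ref{sec:subspaces} passes from
profiles to subspaces. Theorem~\ref{thm:main} is proved in Section~\ref{sec:operators} and
Theorem~\ref{thm:meta} in Section~\ref{sec:meta}. The remaining theorems are proved in
Section~\ref{sec:appl}. Two routine proofs are given in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a finite positive Borel measure $\nu$ on $\R^n$, set
\[
  \|\nu\|_q := \Big( \sum_\Box \nu(\Box)^q \Big)^{1/q},
\]
and let $g_*\nu$ be the image of $\nu$ under $g \in \GL$. Non-negative integrable functions are
identified with measures. Inequalities between symmetric matrices are meant in the sense of
quadratic forms, and a scalar $\tau$ is identified with $\tau \, \Id$. The orthogonal projection
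onto a subspace $W$ is $\Pi_W$.

\subsection{Entropy}

We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information.
For a probability measure $\lambda$ and a finite measure $\nu$, let
$D(\lambda\|\nu) = \int \log \frac{d\lambda}{d\nu} \, d\lambda$, with value $\infty$ if
$\lambda \not\ll \nu$. We use the chain rules, the data processing inequality, Pinsker's inequality,
and the joint convexity and weak lower semicontinuity of $D$; see \cite{PW}.
Gibbs' inequality states that, for bounded $\psi$,
\begin{equation}\label{eq:gibbs}
  \int \psi \, d\lambda - D(\lambda\|\nu) \leq \log \int e^\psi \, d\nu ,
\end{equation}
with equality if $\lambda$ is proportional to $e^\psi \nu$. If $Z$ has law $\lambda$, then
$\lambda_U$ denotes its conditional law given another random variable $U$, and
\begin{equation}\label{eq:cond}
  \E \, D(\lambda_U \| \nu) = D(\lambda\|\nu) + I(U;Z).
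\end{equation}

Let $\mathcal{M}$ be the set of probability measures on $\R^n$ with finite second moment, and let
$Z$ have law $\lambda \in \mathcal{M}$. An \emph{observation of $Z$ with precision $\Theta \geq 0$}
is $Y = \Theta^{1/2} Z + \Xi$, where $\Xi$ is a standard Gaussian vector independent of everything
else. Put
\[
  I_\lambda(\Theta) := I(Z;Y) = h(Y) - h(\Xi).
\]
Two observations $Y, Y'$ with precisions $A, B$ are together equivalent to one with precision $A+B$,
since $A^{1/2}Y + B^{1/2}Y'$ is a sufficient statistic. If $Y$ has precision $A$, the chain rule and
the maximality of Gaussian entropy give
\begin{align}
  I_\lambda(A+B) &= I_\lambda(A) + \E \, I_{\lambda_Y}(B), \label{eq:chain} \\
  0 \leq I_\lambda(A) - \E \, I_{\lambda_U}(A) &= I(U;Y) \leq I(U;Z), \label{eq:concave} \\
  I_\lambda(A) &\leq \tfrac12 \tr (A \Cov \lambda). \label{eq:gauss}
\end{align}

\subsection{Profiles}

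\begin{definition}
A \emph{profile} is a real function $F$ on the positive definite $n \times n$ matrices such that
$F(\Id) = 0$ and, whenever $0 < \Theta \leq \Theta'$ and $A \geq 0$,
\begin{enumerate}
\item[(F1)] $0 \leq F(\Theta') - F(\Theta) \leq \frac12 \log (\det \Theta' / \det \Theta)$;
\item[(F2)] $F(\Theta + A) - F(\Theta) \geq F(\Theta' + A) - F(\Theta')$.
\end{enumerate}
\end{definition}

Each $I_\lambda$ satisfies (F1) and (F2). Indeed, monotonicity follows from \eqref{eq:chain}.
The quantity $I_\lambda(\Theta) - \frac12 \log\det\Theta = h(Z + \Theta^{-1/2}\Xi) - h(\Xi)$
is non-increasing in $\Theta$, because adding independent noise does not decrease $h$.
Finally, (F2) follows from \eqref{eq:chain} and the first inequality in \eqref{eq:concave}.

Condition (F1) implies the Lipschitz bound
\begin{equation}\label{eq:lip}
  |F(\Theta') - F(\Theta)| \leq nt/2
  \qquad \text{if} \quad e^{-t}\Theta \leq \Theta' \leq e^t \Theta .
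\end{equation}
Hence the profiles form a compact metrizable space under locally uniform convergence.
For $L > 0$, let $\prof_L$ be the set of profiles such that
\begin{equation}\label{eq:FL}
  |F(e^t\Theta) - F(\Theta) - F(e^t)| \leq n \, |t| \, \|\log\Theta\| / L
  \qquad \text{for all} \quad t \in \R, \ \Theta > 0 .
\end{equation}
These compact sets decrease, as $L \to \infty$, to the set $\prof$ of \emph{homogeneous} profiles.
For $F \in \prof$ there is $\alpha \geq 0$ such that $F(e^t\Theta) = F(\Theta) + \alpha t$.

For a subspace $E$, the function $F_E(\Theta) := \log J_E(\Theta^{1/2})$ belongs to $\prof$.
Indeed, it is the limit of $I_\lambda - I_\lambda(\Id)$ for Gaussian $\lambda$ with covariance
$t \, \Pi_E$, as $t \to \infty$. Note that $F_E(g^Tg) = \log J_E(g)$. We set
\[
  \beta(\mu) := \max_{F \in \prof} \int e^{-s F(g^T g)} \, d\mu(g),
\]
and define $\beta_L(\mu)$ in the same way with $\prof_L$ in place of $\prof$.
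By compactness, $\beta_L(\mu) \to \beta(\mu)$ as $L \to \infty$.

\section{A multiscale norm}\label{sec:norm}

\subsection{Definition and basic properties}

For $R > 0$ and a finite positive measure $\nu \neq 0$, define
\begin{equation}\label{eq:N}
  \bar I_R(\lambda) := \frac1R \int_0^R I_\lambda(e^{-t}) \, dt,
  \qquad
  \log \NR(\nu) := \sup_{\lambda \in \mathcal{M}}
     \Big\{ - D(\lambda\|\nu) - \frac sq \, \bar I_R(\lambda) \Big\},
\end{equation}
and put $\NR(0) = 0$. The following lemma is proved in Appendix~\ref{app:norm}.

\begin{lemma}\label{lem:norm}
The functional $\NR$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\NR(\nu) \asymp \|\nu\|_q$, with constants depending only on $n$ and $R$.
\item $\NR$ is monotone, positively homogeneous and subadditive. For every finite positive measure
      $\kappa$, it satisfies $\NR(\kappa * \nu) \leq \kappa(\R^n) \, \NR(\nu)$.
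\item If $\kappa \in \mathcal{M}$, then $\NR(\nu) \leq e^{\tr(\Cov \kappa)/R} \, \NR(\kappa * \nu)$.
\item $|\log \NR(g_*\nu) - \log \NR(\nu)| \leq n \log \max\{\|g\|, \|g^{-1}\|\}$ for $g \in \GL$.
\end{enumerate}
\end{lemma}

\subsection{One step of the random walk}

\begin{proposition}\label{prop:step}
Let $\mu$ be a compactly supported probability measure on $\GL$, and let $\eps > 0$.
There are arbitrarily large $R$ such that, for all finite positive measures $\nu$,
\[
  \int \NR(g_*\nu)^q \, d\mu(g) \leq e^\eps \, \beta(\mu) \, \NR(\nu)^q .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:lip} and Lemma~\ref{lem:norm}(iv), the functions $g \mapsto F(g^Tg)$ and
$g \mapsto \log \NR(g_*\nu)$ are equicontinuous, uniformly in $F$, $\nu$ and $R$.
We may therefore assume that $\mu$ has finite support $\Gamma$. Fix $r \geq 0$ such that
$e^{-r} \leq g^Tg \leq e^r$ on $\Gamma$. We take $R = LM$, where $L \geq r+1$ is chosen first and
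the integer $M$ afterwards. Let $\nu \neq 0$, and put
\[
  \Sigma := \log \int \NR(g_*\nu)^q \, d\mu(g) - \log \NR(\nu)^q .
\]

\textbf{Step 1.} \emph{(A coupling).}
Let $\mu'$ be the probability measure on $\Gamma$ proportional to $\NR(g_*\nu)^q \mu(g)$.
Fix $\delta > 0$. Since $D(g_*\lambda \| g_*\nu) = D(\lambda\|\nu)$, there are
$\lambda_g \in \mathcal{M}$ with
\[
  q \log \NR(g_*\nu) \leq - q D(\lambda_g\|\nu) - s \bar I_R(g_*\lambda_g) + \delta,
  \qquad g \in \Gamma .
\]
Let $\gamma$ have law $\mu'$, let $Z$ have conditional law $\lambda_\gamma$, and let $\lambda$ be
the law of $Z$. The equality case of \eqref{eq:gibbs}, together with \eqref{eq:cond}, gives
\[
  \log \int \NR(g_*\nu)^q \, d\mu
  \leq \delta - D(\mu'\|\mu) - q D(\lambda\|\nu) - q I(\gamma;Z)
       - s \, \E \, \bar I_R(\gamma_*\lambda_\gamma).
\]
On the other hand, \eqref{eq:N} and \eqref{eq:concave} give
\[
  \log \NR(\nu)^q \geq - q D(\lambda\|\nu) - s \, \E \, \bar I_R(\lambda_\gamma) - s I(\gamma;Z).
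\]
Since $q - s = 1$, it follows that
\begin{equation}\label{eq:step1}
  \Sigma \leq \delta - D(\mu'\|\mu) - I(\gamma;Z) - \frac sR \int_0^R \Delta(t) \, dt,
\end{equation}
where
$\Delta(t) := \E \big[ I_{\lambda_\gamma}(e^{-t}\gamma^T\gamma) - I_{\lambda_\gamma}(e^{-t}) \big]$.

\medskip

\textbf{Step 2.} \emph{(Most scales carry little information on $\gamma$).}
For $j \in \Z$, let $Y_j$ be an observation of $Z$ with precision $\tau_j := e^{-(j+2)L}$. Put
$\eta_j := I(\gamma;Y_{j-3}) - I(\gamma;Y_j)$. Then $\eta_j = I(\gamma;Y' \,|\, Y_j) \geq 0$,
where $Y'$ is a further observation with precision $\tau_{j-3} - \tau_j$. By telescoping,
\begin{equation}\label{eq:eta}
  \sum_{j=0}^{M-1} \eta_j \leq 3 H(\gamma) \leq 3 \log \#\Gamma .
\end{equation}

\medskip

\textbf{Step 3.} \emph{(Removing the dependence on $\gamma$).}
Fix $j$ and $t \in [jL,(j+1)L]$, and write $Y = Y_j$ and $A_g = e^{-t} g^Tg$. We claim that
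\begin{equation}\label{eq:step3}
  \Delta(t) \geq \E \big[ I_{\lambda_Y}(A_\gamma) - I_{\lambda_Y}(e^{-t}) \big]
     - n e^{r-L} - \eta_j - C_n e^{2L} \eta_j^{1/4} .
\end{equation}
For $g \in \Gamma \cup \{\Id\}$ we have $\tau_j \leq e^{r-L} A_g$ and
$A_g \leq \tau_{j-3} - \tau_j$. By \eqref{eq:lip}, adding $\tau_j$ to both precisions changes
$\Delta(t)$ by at most $n e^{r-L}$. Hence \eqref{eq:chain} and \eqref{eq:concave} yield
\[
  \Delta(t) + n e^{r-L}
  \geq \E \big[ I_{\lambda_{\gamma,Y}}(A_\gamma) - I_{\lambda_{\gamma,Y}}(e^{-t}) \big]
  \geq \E \big[ I_{\lambda_{\gamma,Y}}(A_\gamma) - I_{\lambda_{Y}}(e^{-t}) \big].
\]
For fixed values $g,y$ of $\gamma,Y$, let $v$ and $w$ be the densities of $A_g^{1/2}Z + \Xi$ when
$Z$ has law $\lambda_{g,y}$ and $\lambda_y$, respectively. Since $w \leq 1$,
\begin{equation}\label{eq:vw}
  I_{\lambda_{g,y}}(A_g) - I_{\lambda_y}(A_g) = h(v) - h(w)
  = - D(v\|w) - \int (w-v) \, |\log w| .
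\end{equation}
An observation with precision $A_g$ can be produced from $Y'$ by applying a linear map and adding
independent noise. So data processing gives
$\E \, D(v\|w) \leq I(\gamma;Y' \,|\, Y) = \eta_j$, and Pinsker's inequality gives
$\E \int (w-v)_+ \leq \eta_j^{1/2}$.

Let $x_0$ be the mean of $w$. Where $w(x) \geq e^{-|x-x_0|}$, we have
$\log^2 w(x) \leq |x-x_0|^2$. Elsewhere, $w \log^2 w \lesssim w^{1/2} \leq e^{-|x-x_0|/2}$. Thus
\[
  \int w \log^2 w \leq C_n + \tau_{j-3} \tr \Cov \lambda_y .
\]
Moreover, $\E \tr \Cov \lambda_Y \leq \E \, |Z - \tau_j^{-1/2} Y|^2 = n/\tau_j$.
Therefore $\E \int w \log^2 w \leq C_n e^{3L}$. By the Cauchy--Schwarz inequality,
\[
  \E \int (w-v)_+ \, |\log w|
  \leq \Big( \E \int (w-v)_+ \Big)^{1/2} \Big( \E \int w \log^2 w \Big)^{1/2}
  \leq C_n e^{2L} \eta_j^{1/4}.
\]
Taking expectations in \eqref{eq:vw} now proves \eqref{eq:step3}.

\medskip

\textbf{Step 4.} \emph{(Completing the proof).}
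For each value $y$ of $Y_j$, define the profile
\[
  F_{j,y}(\Theta) := \frac1L \int_{jL}^{(j+1)L}
     \big[ I_{\lambda_y}(e^{-t}\Theta) - I_{\lambda_y}(e^{-t}) \big] \, dt .
\]
By \eqref{eq:lip}, the integrand is bounded by $n \|\log\Theta\|/2$. The quantity
$F_{j,y}(e^x\Theta) - F_{j,y}(e^x)$ is the average of the same integrand over the interval shifted
by $-x$. Hence $F_{j,y} \in \prof_L$.

Let $\mu'_{Y_j}$ be the conditional law of $\gamma$ given $Y_j$. By data processing and \eqref{eq:cond},
\[
  D(\mu'\|\mu) + I(\gamma;Z) \geq D(\mu'\|\mu) + I(\gamma;Y_j) = \E \, D(\mu'_{Y_j}\|\mu).
\]
Applying \eqref{eq:gibbs} for each value of $Y_j$, we obtain
\[
  - D(\mu'\|\mu) - I(\gamma;Z) - s \, \E \, F_{j,Y_j}(\gamma^T\gamma) \leq \log \beta_L(\mu).
\]
We average this over $0 \leq j < M$ and use \eqref{eq:step1} and \eqref{eq:step3}. The result is
\[
  \Sigma \leq \log \beta_L(\mu) + \delta + s n e^{r-L}
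     + \frac sM \sum_{j=0}^{M-1} \big( \eta_j + C_n e^{2L} \eta_j^{1/4} \big).
\]
Choose $\delta$ and $L$ so that the first three terms add up to at most $\log\beta(\mu) + \eps/2$.
By \eqref{eq:eta} and Jensen's inequality, the last term is at most $\eps/2$ for all large $M$,
uniformly in $\nu$.
\end{proof}

\section{From profiles to subspaces}\label{sec:subspaces}

\subsection{Profiles at infinity}

\begin{lemma}\label{lem:HN}
For every $F \in \prof$ there are finitely many subspaces $E_j$ and weights $c_j \geq 0$ with
$\sum_j c_j = 1$ such that, for every symmetric matrix $X$,
\[
  \liminf_{m \to \infty} \frac{F(e^{mX})}{m}
  \geq \sum_j c_j \limsup_{m \to \infty} \frac{F_{E_j}(e^{mX})}{m} .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{(A submodular function).}
For a subspace $W$ and $t \geq 0$, put $f_W(t) := F(e^{t\Pi_W})$.
By (F2) with $\Theta' = e^x$, and by homogeneity,
\begin{equation}\label{eq:incr}
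  F\big(\Theta + (e^{x+t} - e^x) \Pi_W\big) - F(\Theta) \geq f_W(t)
  \qquad \text{if} \quad 0 < \Theta \leq e^x .
\end{equation}
Taking $\Theta = e^{x\Pi_W}$ with $x \geq 0$ shows that $f_W$ is superadditive.
Hence $\rho(W) := \lim_{t \to \infty} f_W(t)/t$ exists. We have $\rho(\{0\}) = 0$, and (F1) gives
\begin{equation}\label{eq:rho}
  0 \leq \rho(W') - \rho(W) \leq \tfrac12 (\dim W' - \dim W)
  \qquad \text{for} \quad W \subset W'.
\end{equation}
If $A \geq 0$ has range $W$, then $F(\Id + e^tA) = f_W(t) + O(1)$ by \eqref{eq:lip}.
Apply (F2) with $\Theta = \Id + e^t\Pi_{W \cap W'}$, $\Theta' = \Theta + e^t\Pi_{W'}$ and
$A = e^t\Pi_W$. Letting $t \to \infty$, we find
\begin{equation}\label{eq:submod}
  \rho(W) - \rho(W \cap W') \geq \rho(W + W') - \rho(W')
\end{equation}
for all subspaces $W, W'$.

\medskip

\textbf{Step 2.} \emph{(The filtration).}
Put $U_0 = \{0\}$. Given $U_{j-1} \neq \R^n$, let $a_j$ be the largest number such that
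\[
  \phi(U) := \rho(U) - \rho(U_{j-1}) - a_j (\dim U - \dim U_{j-1}) \geq 0
  \qquad \text{for all} \quad U \supset U_{j-1}.
\]
Then $\phi$ vanishes at some $U_j \supsetneq U_{j-1}$. To see this, let $k > \dim U_{j-1}$ be the
largest dimension in which $\inf\phi = 0$. There is $\delta > 0$ such that $\phi \geq \delta$ in
all larger dimensions. By \eqref{eq:submod}, $\phi(U+U') \leq \phi(U) + \phi(U')$. So at most one
$U$ of dimension $k$ satisfies $\phi(U) < \delta/2$, and the infimum is attained.

We obtain a chain $U_0 \subsetneq \dots \subsetneq U_l = \R^n$. Evaluating $\phi$ at $U_{j+1}$
shows that $a_j \leq a_{j+1}$, and \eqref{eq:rho} shows that $0 \leq a_j \leq 1/2$.
For any subspace $W$, \eqref{eq:submod} gives
\begin{align*}
  \rho(W \cap U_j) - \rho(W \cap U_{j-1})
  &\geq \rho\big((W \cap U_j) + U_{j-1}\big) - \rho(U_{j-1}) \\
  &\geq a_j \big( \dim (W \cap U_j) - \dim (W \cap U_{j-1}) \big).
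\end{align*}
Put $a_0 = 0$ and $a_{l+1} = 1/2$. For $1 \leq j \leq l+1$, let $c_j := 2(a_j - a_{j-1})$ and
$E_j := U_{j-1}^\perp$. Write
\[
  r_E(W) := \dim W - \dim (W \cap E^\perp) = \dim E - \dim (E \cap W^\perp).
\]
Summation by parts yields
\begin{equation}\label{eq:mixture}
  \rho(W) \geq \frac12 \sum_j c_j \, r_{E_j}(W), \qquad \text{with equality for } W = \R^n .
\end{equation}

\medskip

\textbf{Step 3.} \emph{(Evaluation along a ray).}
Let $x_1 > \dots > x_k$ be the eigenvalues of $X$, and let $W_i$ be the sum of the eigenspaces of
$x_1, \dots, x_i$. The matrices $\Theta_i := e^{m \min(X,x_i)}$ satisfy
\[
  \Theta_i = \Theta_{i+1} + (e^{mx_i} - e^{mx_{i+1}}) \Pi_{W_i},
  \qquad \Theta_{i+1} \leq e^{mx_{i+1}} .
\]
Also $\Theta_1 = e^{mX}$ and $F(\Theta_k) = m x_k \, \rho(\R^n)$. Summing \eqref{eq:incr} over $i$,
we get
\begin{equation}\label{eq:ray1}
  \liminf_{m \to \infty} \frac{F(e^{mX})}{m}
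  \geq x_k \, \rho(\R^n) + \sum_{i<k} (x_i - x_{i+1}) \, \rho(W_i).
\end{equation}
Given $E$, choose an orthonormal basis of $E$ adapted to the flag $(E \cap W_i^\perp)_i$.
Hadamard's inequality then gives
\begin{equation}\label{eq:ray2}
  \frac{F_E(e^{mX})}{m}
  \leq \frac12 \Big( x_k \, r_E(\R^n) + \sum_{i<k} (x_i - x_{i+1}) \, r_E(W_i) \Big).
\end{equation}
The lemma follows from \eqref{eq:mixture}, \eqref{eq:ray1} and \eqref{eq:ray2}.
\end{proof}

\subsection{The pressure}

We use the multiplicative ergodic theorem in the following form \cite{Ose,Kai}.
If $(g_i)$ is a stationary sequence in a compact subset of $\GL$, then almost surely there is a
symmetric matrix $X$, depending on the sequence, such that
\begin{equation}\label{eq:ose}
  e^{-o(m)} \, e^{mX} \leq S_m^T S_m \leq e^{o(m)} \, e^{mX} .
\end{equation}

\begin{proposition}\label{prop:pressure}
We have $\lim_m \frac1m \log \beta(\mu^{*m}) = \press(\mu,s)$. Moreover, there is a subspace $E$ with
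\begin{equation}\label{eq:attained}
  \limsup_{m \to \infty} \frac1m \log \E \, J_E(S_m)^{-s} = \press(\mu,s).
\end{equation}
\end{proposition}

\begin{proof}
The group $\GL$ acts continuously on $\prof$ by $(gF)(\Theta) := F(g^T\Theta g) - F(g^Tg)$.
The function $c(g,F) := F(g^Tg)$ satisfies $c(hg,F) = c(h,gF) + c(g,F)$. Hence
$\beta_m := \beta(\mu^{*m})$ is submultiplicative, and $\frac1m \log\beta_m$ converges to its
infimum $B$. Since $F_E \in \prof$, we have $B \geq \press(\mu,s)$. It therefore suffices to find
$E$ for which the left side of \eqref{eq:attained} is at least $B$.

\medskip

\textbf{Step 1.} \emph{(A stationary measure).}
Let $\Omega = (\operatorname{supp}\mu)^{\mathbb{N}}$, and define $\mathsf{T}$ on the compact space
$\prof \times \Omega$ by $\mathsf{T}(F,g_1,g_2,\dots) = (g_1F,g_2,g_3,\dots)$.
For a probability measure $\mathsf{P}$ on this space, let $D_m(\mathsf{P})$ be the relative entropy
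of the law of $(F,g_1,\dots,g_m)$ with respect to $\operatorname{law}(F) \otimes \mu^{\otimes m}$.
The functional $D_m$ is convex and weakly lower semicontinuous.

Let $F_k$ attain the maximum $\beta_k$. Let $\mathsf{P}_k$ be the product of $\delta_{F_k}$ with the
probability measure $\beta_k^{-1} e^{-s c(S_k,F_k)} \mu^{\otimes\mathbb{N}}$. Under $\mathsf{P}_k$,
let $d_i$ be the mean relative entropy, with respect to $\mu$, of the conditional law of $g_i$ given
$g_1,\dots,g_{i-1}$. Then $d_i = 0$ for $i > k$. The equality case of \eqref{eq:gibbs} and the chain
rule give
\[
  kB \leq \log\beta_k = - s \, \E_{\mathsf{P}_k} c(S_k,F) - \sum_i d_i .
\]
Since $S_iF_k$ is a function of $g_1,\dots,g_i$, we have
$D_m(\mathsf{T}^i_*\mathsf{P}_k) \leq d_{i+1} + \dots + d_{i+m}$. By convexity and the cocycle
identity, the measure $\mathsf{P} = \frac1k \sum_{i=0}^{k-1} \mathsf{T}^i_*\mathsf{P}_k$ satisfies
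\begin{equation}\label{eq:stat}
  B \leq - s \, \E_{\mathsf{P}} \, c(g_1,F) - \frac1m D_m(\mathsf{P})
  \qquad \text{for all} \quad m \geq 1 .
\end{equation}
From now on, let $\mathsf{P}$ be a weak limit point of these measures as $k \to \infty$.
It is $\mathsf{T}$-invariant and still satisfies \eqref{eq:stat}.

\medskip

\textbf{Step 2.} \emph{(Choosing a profile).}
By Birkhoff's theorem, $\chi := \lim_m c(S_m,F)/m$ exists $\mathsf{P}$-almost surely and has the same
mean as $c(g_1,F)$. Let $\mathsf{P}^F$ be the conditional law of $(g_i)$ given $F$, with expectation
$\E^F$. Let $h_m(F)$ be the relative entropy of the $\mathsf{P}^F$-law of $(g_1,\dots,g_m)$ with
respect to $\mu^{\otimes m}$. The mean of $h_m(F)$ is $D_m(\mathsf{P})$. By \eqref{eq:stat} and
Fatou's lemma,
\begin{equation}\label{eq:goodF}
  B \leq - s \, \E^F \chi - \liminf_{m \to \infty} \frac{h_m(F)}{m}
\end{equation}
for a set of $F$ of positive measure. Fix such an $F$ for which, in addition, $\chi$ exists and
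\eqref{eq:ose} holds $\mathsf{P}^F$-almost surely.

\medskip

\textbf{Step 3.} \emph{(Choosing a subspace).}
Let $E_j$ and $c_j$ be given by Lemma~\ref{lem:HN} for this $F$, and put
$\chi_E := \limsup_m \frac1m \log J_E(S_m)$. By \eqref{eq:ose} and \eqref{eq:lip}, we have
$\chi \geq \sum_j c_j \chi_{E_j}$ almost surely. So $\E^F\chi_E \leq \E^F\chi$ for some $E = E_j$.
By \eqref{eq:gibbs},
\[
  \frac1m \log \E \, J_E(S_m)^{-s}
  \geq - s \, \E^F \Big[ \frac1m \log J_E(S_m) \Big] - \frac{h_m(F)}{m}.
\]
The variables $\frac1m \log J_E(S_m)$ are uniformly bounded. Hence Fatou's lemma and
\eqref{eq:goodF} show that the upper limit of the right side is at least $B$.
\end{proof}

Combining the two propositions gives the result for measures.

\begin{theorem}\label{thm:measures}
For every $\eps > 0$ there are $k \geq 1$ and arbitrarily large $R$ such that
\begin{equation}\label{eq:block}
  \E \, \NR\big((S_k)_*\nu\big)^q \leq e^{k(\press(\mu,s) + \eps)} \, \NR(\nu)^q
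\end{equation}
for all finite positive measures $\nu$. Consequently, for all $m \geq 1$,
\[
  \E \, \|(S_m)_*\nu\|_q^q \leq C_\eps \, e^{m(\press(\mu,s) + \eps)} \, \|\nu\|_q^q .
\]
\end{theorem}

\begin{proof}
Choose $k$ with $\log\beta(\mu^{*k}) < k(\press(\mu,s) + \eps)$, and apply
Proposition~\ref{prop:step} to $\mu^{*k}$. For the second claim, iterate \eqref{eq:block} and use
parts (i) and (iv) of Lemma~\ref{lem:norm}.
\end{proof}

\section{Products of convolution-dominated operators}\label{sec:operators}

\subsection{Almost contractivity}

A family of non-negative functions in $L^1(\R^n)$ is \emph{tight} if it is bounded in $L^1$ and
$\int_{|x|>r} \Psi \to 0$ as $r \to \infty$, uniformly over the family.

\begin{lemma}\label{lem:local}
Let a tight family and $\eps > 0$ be given. The following holds for all sufficiently large $R$.
If $T$ is a contraction on $L^2(\R^n)$ that is dominated along $\Id$ with an envelope $\Psi$ from
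the family, then
\[
  \NR(|Tu|^2) \leq e^\eps \, \NR(|u|^2) \qquad \text{for all} \quad u \in L^2(\R^n).
\]
\end{lemma}

\begin{proof}
Let $\delta > 0$, and choose $r$ so that $\Psi_1 := \Psi \cdot 1_{|x|>r}$ has integral at most
$\delta$ for all $\Psi$ in the family. Write $T = T_0 + T_1$, where the kernel of $T_0$ is that of
$T$ restricted to $|x-y| \leq r$. Then $\|T_0\|_{L^2 \to L^2} \leq 1 + \delta$.
By the Cauchy--Schwarz inequality, $|T_1u|^2 \leq \delta \, \Psi_1 * |u|^2$.
So Lemma~\ref{lem:norm}(ii) gives $\NR(|T_1u|^2) \leq \delta^2 \, \NR(|u|^2)$.

Let $\kappa$ be the probability density proportional to $e^{-|x|/r'}$. Here $r'$ is so large that
$(e^{r/r'} - 1)\|\Psi\|_{L^1} \leq \delta$ for all $\Psi$ in the family. Fix $x_0$, and let
$w = \kappa(x_0 - \cdot)^{1/2}$. The operator $wT_0w^{-1} - T_0$ has envelope $(e^{r/r'} - 1)\Psi$.
Thus $\|wT_0u\|_{L^2} \leq (1+2\delta)\|wu\|_{L^2}$. Since $x_0$ is arbitrary,
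\[
  \kappa * |T_0u|^2 \leq (1+2\delta)^2 \, \kappa * |u|^2 .
\]
Parts (iii) and (ii) of Lemma~\ref{lem:norm} now give
$\NR(|T_0u|^2) \leq (1+3\delta)^2 \, \NR(|u|^2)$ for large $R$. Finally,
$|Tu|^2 \leq (1+\delta)|T_0u|^2 + (1+\delta^{-1})|T_1u|^2$. The claim follows from the
subadditivity of $\NR$ if $\delta$ is small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\textbf{Step 1.} \emph{(The upper bound).}
Let $D_gu := |\det g|^{-1/2} \, u \circ g^{-1}$. This operator is unitary on $L^2$. It satisfies
$|D_gu|^2 = g_*|u|^2$ and $D_g(\Phi * u) = (g_*\Phi) * D_gu$. By assumption,
\begin{equation}\label{eq:Ti}
  |T_iu| \leq |\det g_i|^{-1/2} \, \Phi * D_{g_i}|u| .
\end{equation}
Let $k$ be as in Theorem~\ref{thm:measures}. The contraction $T_k \cdots T_1 D_{S_k}^{-1}$ is
dominated along $\Id$ with envelope
\[
  |\det S_k|^{-1/2} \, \Phi * (g_k)_*\Phi * \dots * (g_k \cdots g_2)_*\Phi .
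\]
These envelopes form a tight family, since $\mu$ has compact support. The same family serves for
every block of $k$ consecutive factors. Choose $R$ such that both \eqref{eq:block} and
Lemma~\ref{lem:local} hold, the latter with $\eps/q$ in place of $\eps$.

Let $u \in L^2 \cap L^p$ and $u_m := T_m \cdots T_1u$. With $S := g_{(j+1)k} \cdots g_{jk+1}$, we obtain
\[
  \NR(|u_{(j+1)k}|^2)^q \leq e^\eps \, \NR\big(S_*|u_{jk}|^2\big)^q .
\]
The matrix $S$ has law $\mu^{*k}$ and is independent of $u_{jk}$. Hence \eqref{eq:block} and
Lemma~\ref{lem:norm}(i) give
\[
  \E \, \big\| |u_{jk}|^2 \big\|_q^q
  \lesssim e^{jk(\press(\mu,s) + 2\eps)} \, \big\| |u|^2 \big\|_q^q
  \leq e^{jk(\press(\mu,s) + 2\eps)} \, \|u\|_{L^p}^p .
\]
Since $\Phi \in \W$, estimate \eqref{eq:Ti} and Young's inequality for sequences show that
\[
  \|T_iv\|_{L^p}^p \lesssim \big\| |v|^2 \big\|_q^q \leq \|v\|_{L^p}^p .
\]
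Writing $m = jk + l$ with $1 \leq l \leq k$ proves \eqref{eq:main}, with $2\eps$ in place of $\eps$.
The estimate extends to all $u \in L^p$ by density.

\medskip

\textbf{Step 2.} \emph{(Sharpness).}
Let $E$ be as in \eqref{eq:attained}, and put $E_0 = E$ and $E_i = S_iE$. Decompose
$y = y' + y'' \in E_{i-1} \oplus E_{i-1}^\perp$ and $x = x' + x'' \in E_i \oplus E_i^\perp$.
Let $\psi$ be the $L^1$-normalized indicator of the unit ball in dimension $\dim E$. Let $\phi$ be
the $L^2$-normalized indicator of the unit ball in dimension $n - \dim E$. In dimension zero, both
are equal to $1$. The kernel
\[
  K_i(x,y) := J_{E_{i-1}}(g_i)^{1/2} \, \phi(x'') \, \psi(x' - g_iy') \, \phi(y'')
\]
defines an $L^2$-contraction $T_i$. These kernels are uniformly bounded and vanish unless
$|x - g_iy| \leq 2 + \|g_i\|$, so they have a common envelope in $\W$.

Fix $m$, and let $u(y) = 1_{|y'| \leq r} \, \phi(y'')$. Then
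$T_m \cdots T_1u(x) = J_E(S_m)^{-1/2} \phi(x'')$ whenever $|S_m^{-1}x'| \leq r - C_m$. Consequently,
\[
  \liminf_{r \to \infty} \frac{\E \, \|T_m \cdots T_1u\|_{L^p}^p}{\|u\|_{L^p}^p}
  \geq \E \, J_E(S_m)^{1 - p/2},
\]
and \eqref{eq:attained} completes the proof. \qed

\section{Metaplectic operators}\label{sec:meta}

\subsection{Lower bounds}

We refer to \cite{Fol,Gro} for the following facts. The operator $U_g$ is determined up to a
unimodular constant. Up to such constants, $U_gU_h = U_{gh}$ and $U_g\pi(z) = \pi(gz)U_g$.
The transform $V$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. The function $|VU_g\varphi|^2$
is the centered Gaussian density with covariance $(gg^T + \Id)/(4\pi)$.

Let $\omega(z,z') = \mathcal{J}z \cdot z'$ be the symplectic form, and let
$E^\omega = (\mathcal{J}E)^\perp$. A subspace $E$ is \emph{isotropic} if $E \subset E^\omega$.
The next lemma is proved in Appendix~\ref{app:sympl}. It shows that, for $\mu$ supported on $\Sp$,
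the subspace in \eqref{eq:attained} can be chosen isotropic.

\begin{lemma}\label{lem:sympl}
For every subspace $E \subset \R^{2d}$ there is $c_E > 0$ such that
\[
  J_{E^\omega}(g) = J_E(g) \geq c_E \, J_{E \cap E^\omega}(g)
  \qquad \text{for all} \quad g \in \Sp .
\]
\end{lemma}

\begin{lemma}\label{lem:lower}
There is $c_p > 0$ such that $A_p(\sigma) \geq c_p \int J_E(g)^{-s} \, d\sigma(g)$ for every
compactly supported probability measure $\sigma$ on $\Sp$ and every isotropic subspace $E$.
\end{lemma}

\begin{proof}
Let $W = (E + \mathcal{J}E)^\perp$, so that $E^\omega = E \oplus W$. For $t > 1$, the matrix
$a = t \, \Pi_E + t^{-1}\Pi_{\mathcal{J}E} + \Pi_W$ is symplectic. Let $z$ be a centered Gaussian
vector with covariance $(t^2 - 1)\Pi_W/(4\pi)$. The mean of the rank-one projections onto
$\pi(z)U_a\varphi$ is a positive operator of trace one. Write it as
$\sum_k \langle \cdot, f_k \rangle f_k$ with orthogonal $f_k$. Then
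\[
  G_g := \sum_k |VU_gf_k|^2 = \E \, |VU_{ga}\varphi(\cdot - gz)|^2
\]
is the centered Gaussian density with covariance $(gBg^T + \Id)/(4\pi)$, where
$B = t^2\Pi_{E^\omega} + t^{-2}\Pi_{\mathcal{J}E}$.

Let $f = \sum_k \pm f_k$ with independent random signs. By the inequalities of Jensen and Khintchine,
$\E \|U_gf\|_{M^p}^p \geq \int G_g^q$ and $c_p \, \E \|f\|_{M^p}^p \leq \int G_{\Id}^q$. Therefore
\[
  A_p(\sigma)
  \geq c_p \int \Big( \frac{\det(gBg^T + \Id)}{\det(B + \Id)} \Big)^{-s/2} \, d\sigma(g).
\]
As $t \to \infty$, the quotient of determinants tends to $J_{E^\omega}(g)^2 = J_E(g)^2$.
Fatou's lemma gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:meta}}

The sequence $A_p(\mu^{*m})$ is submultiplicative, so the limit exists. It is at least
$\press(\mu,s)$ by \eqref{eq:attained} and Lemmas~\ref{lem:sympl} and \ref{lem:lower}.

For the converse, consider the contractions $T_i := VU_{g_i}V^*$ on $L^2(\R^{2d})$.
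The kernel of $T_i$ has modulus
\[
  |\langle U_{g_i}\pi(y)\varphi, \pi(x)\varphi \rangle| = |VU_{g_i}\varphi(x - g_iy)| .
\]
Since $\mu$ has compact support, these operators are dominated along $g_i$ with a common Gaussian
envelope. Moreover, $|T_m \cdots T_1Vf| = |VU_{S_m}f|$ for $f \in L^2(\R^d)$, and $L^2(\R^d)$ is dense
in $M^p(\R^d)$. The upper bound now follows from Theorem~\ref{thm:main}. \qed

\section{Random rotations, decoupling and other applications}\label{sec:appl}

\subsection{Random rotations}\label{sub:rot}

We treat two cases together.
\begin{enumerate}[label=(\alph*)]
\item $G = \SL$, $K = \SO(n)$ and $s \leq n$. All subspaces are called admissible, and
      $\mathcal{A}(\sigma) := \sup_{\nu \neq 0} \|\nu\|_q^{-q} \int \|g_*\nu\|_q^q \, d\sigma(g)$.
\item $G = \Sp$, $K = \Sp \cap \SO(2d)$ and $s \leq d+1$. The isotropic subspaces are called
      admissible, and $\mathcal{A} := A_p$.
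\end{enumerate}
In both cases $\mathcal{A}$ is submultiplicative, and $\mathcal{A}(\delta_g)$ is locally bounded.
Hence $\mathcal{A}(\delta_g) \leq C\|g\|^C$. Let $m_K$ be the Haar probability measure of $K$.

The group $K$ acts transitively on the admissible subspaces of a given dimension $j$.
In case (a), the tangent space of this manifold at $E$ is $\operatorname{Hom}(E,\R^n/E)$, so $g$
acts with Jacobian $J_E(g)^{-n}$. In case (b), the tangent space is an extension of
$\operatorname{Sym}^2E^*$ by $\operatorname{Hom}(E,E^\omega/E)$, so the Jacobian is
$J_E(g)^{-(2d-j+1)}$, where $2d-j+1 \geq d+1$. The Jacobian has mean $1$. By Jensen's inequality,
\begin{equation}\label{eq:RN}
  \int_K J_E(gk)^{-s} \, dk \leq 1
  \qquad \text{for all } g \in G \text{ and all admissible } E .
\end{equation}
The pressure is attained on an admissible subspace. Iterating \eqref{eq:RN} therefore shows that
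$\press(\mu,s) = 0$ for every right $K$-invariant $\mu$ on $G$.

\begin{proposition}\label{prop:rot}
In both cases, $\mathcal{A}(\delta_g * m_K) \leq C_\eps \|g\|^\eps$ for all $g \in G$ and $\eps > 0$.
\end{proposition}

\begin{proof}
We use the Cartan decomposition $G = K\exp(\mathfrak{a}^+)K$. In case (a), $\mathfrak{a}^+$ consists
of the traceless matrices $\diag(x_1,\dots,x_n)$ with decreasing entries. In case (b), it consists of
the matrices $\diag(x_1,\dots,x_d,-x_1,\dots,-x_d)$ with $x_1 \geq \dots \geq x_d \geq 0$.
The constants $C$ below depend only on $G$ and $p$.

Fix $X \in \mathfrak{a}^+$, and let $\mu = m_K * \delta_{e^X} * m_K$. For $j$ at most the rank of $G$,
let $E_j$ be the span of the first $j$ basis vectors, and put
$\chi_j := x_1 + \dots + x_j = \log\|\wedge^j e^X\|$. Each variable $\log J_{S_{i-1}E_j}(g_i)$ has
the law of $\log J_{E_j}(e^Xk)$ with $k$ uniform in $K$. This quantity is at least
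$\chi_j + \log|M_j(k)|$, where $M_j$ is the upper left $j \times j$ minor. The function $\log|M_j|$
is integrable, because $M_j$ is a non-zero real analytic function on the compact connected group $K$.
So the non-negative random variable $m\chi_j - \log\|\wedge^jS_m\|$ has mean at most $Cm$.

It follows that, with probability at least $1/2$, we have $S_m \in Ke^YK$ for some
$Y \in \mathfrak{a}^+$ with $\|Y - mX\| \leq Cm$. Given $Y$, the law of $S_m$ is
$m_K * \delta_{e^Y} * m_K$. Therefore
\[
  \mathcal{A}(\delta_{e^{mX}} * m_K) \leq Ce^{Cm} \, \mathcal{A}(\mu^{*m}) \leq C_X \, e^{(C+1)m}.
\]
The last step uses $\press(\mu,s) = 0$, together with Theorem~\ref{thm:measures} in case (a) and
Theorem~\ref{thm:meta} in case (b).

Now let $T$ be large, and choose a finite $1$-net in $\{X \in \mathfrak{a}^+ : \|X\| = T\}$.
For $Y \in \mathfrak{a}^+$, put $m = \lceil \|Y\|/T \rceil$. Some $X$ in the net satisfies
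$\|Y - mX\| \leq m + T$. Hence $\mathcal{A}(\delta_{e^Y} * m_K) \leq C_T \, e^{C\|Y\|/T}$.
Since $\|Y\| \leq C\log\|e^Y\|$, the claim follows by taking $T$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
The condition $p \leq 2d+4$ means $s \leq d+1$, so the estimate is case (b) of
Proposition~\ref{prop:rot}. For sharpness, let $g = \diag(t^{-1}\Id, t\,\Id)$ with $t$ large, and let
$E = \R^d \times \{0\}$. The Lagrangian Grassmannian has dimension $d(d+1)/2$. So $kE$ is within
distance $t^{-2}$ of $E$ with probability $\asymp t^{-d(d+1)}$. In that event,
$J_E(gk) \lesssim t^{-d}$. Lemma~\ref{lem:lower} gives
$A_p(\delta_g * m_K) \gtrsim t^{d(s-d-1)}$, which is a positive power of $\|g\|$ when $s > d+1$.
\end{proof}

\subsection{Separated sets}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Part (i) is case (a) of Proposition~\ref{prop:rot}, with $q = n+1$ and with $\nu$ the counting
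measure of $\Lambda$.

For (ii), let $M$ be the matrix with columns $x_i - x_0$. Write $M = k_0\Sigma k_0'$ with
$k_0 \in \SO(n)$, $k_0'$ orthogonal and $\Sigma = \diag(\sigma_1,\dots,\sigma_n)$, where
$\sigma_1 \geq \dots \geq \sigma_n > 0$. Then $\sigma_1 \lesssim r$ and $\prod_i \sigma_i \asymp 1$.
So the tuples fall into $O((\log r)^{n-1})$ classes, in each of which $\sigma_i \asymp a_i$ for a
fixed $a = \diag(a_1,\dots,a_n) \in \SL$ with decreasing positive entries.

Fix a tuple in the class of $a$. Suppose that $k_1 \in \SO(n)$ satisfies $|(k_1)_{ij}| \leq a_i/a_j$
for all $i > j$, and put $k = k_1k_0^{-1}$. Then $a^{-1}kM = a^{-1}k_1\Sigma k_0'$ is bounded.
Thus the points $a^{-1}kx_0, \dots, a^{-1}kx_n$ form a set of bounded diameter.
The entries below the diagonal are local coordinates on $\SO(n)$ at the identity. Hence the set of
such $k$ has measure
\[
  \gtrsim \prod_{i>j} \frac{a_i}{a_j} = \prod_j a_j^{-2(n-j)} \gtrsim r^{-n(n-1)} .
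\]
For each $k$, H\"older's inequality shows that the number of $(n+1)$-tuples of bounded diameter in
$a^{-1}k\Lambda$ is $\lesssim \sum_\Box \#(a^{-1}k\Lambda \cap \Box)^{n+1}$. We integrate over $k$,
apply (i) with $\|a^{-1}\| \lesssim r^{n-1}$, and sum over the classes. This proves (ii).
\end{proof}

\subsection{Decoupling}

Let $\chi_j = \chi(\cdot - j)$, $j \in \Z^d$, be a smooth partition of unity with $\chi$ supported in
$[-1,1]^d$. We use the standard description of $M^p$ as the amalgam space
$W(\mathcal{F}L^p,\ell^p)$; see \cite{Fei}:
\begin{equation}\label{eq:amalgam}
  \|f\|_{M^p}^p \asymp \sum_j \|\widehat{\chi_jf}\|_{L^p}^p .
\end{equation}
It implies that $\|f\|_{M^p} \asymp \|\widehat f\|_{L^p}$ for $f$ supported in a fixed compact set.
It also implies that $\|\sum_j f_j\|_{M^p}^p \lesssim \sum_j \|\widehat{f_j}\|_{L^p}^p$ for $f_j$ as
in \eqref{eq:dec}.

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
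By monotonicity in $N$, it suffices to consider $N = b^m$. Let
\[
  G_Q := \begin{pmatrix} N^{-1}\Id & 0 \\ NQ & N \, \Id \end{pmatrix},
  \qquad \text{so that} \qquad
  U_{G_Q}f(y) = N^{d/2} \, e^{\pi i N^2 Qy \cdot y} f(Ny).
\]
We have $S_m = G_{Q'}$, where $Q'$ is the $m$-th partial sum of $Q = \sum_i b^{2-2i}Q_i$.
Since $\|Q - Q'\| \lesssim N^{-2}$, the matrix $G_QS_m^{-1}$ lies in a fixed compact subset of $\Sp$.
Let $A$ be the value of $A_p$ at the law of $G_Q$. By Theorem~\ref{thm:meta},
\[
  A \asymp A_p(\mu^{*m}) = N^{\press(\mu,s)/\log b + o(1)} .
\]
It remains to show that $\Dec_p(\sigma,N) \asymp N^{ds}A$. A change of variables gives
\begin{equation}\label{eq:scale}
  \big\| \widehat{U_{G_Q}f} \big\|_{L^p}^p = N^{-ds} \, \|\mathcal{E}f(\cdot,Q)\|_{L^p}^p .
\end{equation}
If $f = \sum_j f_j$ as in \eqref{eq:dec}, then $U_{G_Q}f$ is supported in $[-2,2]^d$.
So \eqref{eq:scale} and the two consequences of \eqref{eq:amalgam} give
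$\Dec_p(\sigma,N) \lesssim N^{ds}A$.

Conversely, let $f$ be a Schwartz function, and put $f_{i,j} := \chi_i(\cdot/N) \, \chi_j \, f$.
By \eqref{eq:amalgam} and \eqref{eq:scale},
\[
  \|U_{G_Q}f\|_{M^p}^p
  \asymp N^{-ds} \sum_i \Big\| \sum_j \mathcal{E}f_{i,j}(\cdot,Q) \Big\|_{L^p}^p .
\]
For each $i$, the relevant indices $j$ lie in $O(1)$ integer translates of $[-N,N]^d$.
Translating a function only translates the modulus of its image under $\mathcal{E}$ in the variable
$x$. Hence \eqref{eq:dec} applies to each of these translates. Finally,
$\|\widehat{f_{i,j}}\|_{L^p} \lesssim \|\widehat{\chi_jf}\|_{L^p}$, and each $j$ occurs for $O(1)$
values of $i$. Thus $A \lesssim N^{-ds}\Dec_p(\sigma,N)$.
\end{proof}

We close by computing the pressure in the classical case.

\begin{example}[The paraboloid]\label{ex:parab}
Let $\sigma$ be the law of $t \, \Id$, with $t$ uniform in $[0,1]$. This corresponds to $b = 2$ and
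to $Q_i$ uniform in $\{0,\frac14,\frac12,\frac34\} \cdot \Id$. We show that $\press(\mu,2/d) = 0$.

Let $E$ be isotropic of dimension $j \leq d$, spanned by the columns of
$\big(\begin{smallmatrix} A \\ B \end{smallmatrix}\big)$. Then $A^TB$ is symmetric. Consequently,
the images of these columns under $G_{t\Id}$ have the Gram matrix
\[
  N^2 (B + zA)^*(B + zA), \qquad z = t + iN^{-2}.
\]
This identity holds for all $N > 0$ and $t \in \R$, so $B + zA$ has rank $j$ for every non-real $z$.
The greatest common divisor of its maximal minors therefore has only real roots
$t_1,\dots,t_l$, with $l \leq j$. By the Cauchy--Binet formula,
\[
  J_E(G_{t\Id}) \geq c_E \prod_{k=1}^l \big( N \, |z - t_k| \big)
  \qquad \text{for} \quad t \in [0,1], \ N \geq 1 .
\]
Since $\int_\R (N|z - t_k|)^{-2} \, dt = \pi$, H\"older's inequality shows that
$\int_0^1 J_E(G_{t\Id})^{-2/d} \, dt$ is bounded in $N$. By \eqref{eq:attained} and
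Lemma~\ref{lem:sympl}, $\press(\mu,2/d) = 0$. Theorem~\ref{thm:dec} then gives
$\Dec_p(\sigma,N) = N^{d(p/2-1) + o(1)}$ at $p = 2(d+2)/d$, the critical exponent of \cite{BD}.
\end{example}

\appendix

\section{Postponed proofs}

\subsection{The multiscale norm}\label{app:norm}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
(i) Let $Z$ have law $\lambda \in \mathcal{M}$, let $Y = Z + \Xi$, and let $\lfloor\cdot\rfloor$ denote
the coordinatewise integer part. Then
\[
  I_\lambda(\Id)
  = H(\lfloor Z \rfloor) - H(\lfloor Z \rfloor \,|\, Y) + I(Z;Y \,|\, \lfloor Z \rfloor).
\]
The last term is bounded by \eqref{eq:gauss}. The conditional entropy is at most
$H(\lfloor Z \rfloor - \lfloor Y \rfloor)$, which is bounded because this integer vector has bounded
second moment. Together with \eqref{eq:lip}, this gives
$|\bar I_R(\lambda) - H(\lfloor Z \rfloor)| \leq C_n(1+R)$. By data processing,
\[
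  - D(\lambda\|\nu) - \frac sq H(\lfloor Z \rfloor)
  \leq \frac1q \sum_\Box \lambda(\Box) \log \frac{\nu(\Box)^q}{\lambda(\Box)}
  \leq \log\|\nu\|_q .
\]
The first inequality is an equality if $\lambda$ is proportional to $\nu$ on each cube. The second
becomes sharp if $\lambda(\Box)$ is proportional to $\nu(\Box)^q$ on an exhausting sequence of finite
sets of cubes, and zero elsewhere.

(ii) Monotonicity, homogeneity and translation invariance follow from the definition.
For the remaining claims it suffices to prove the following. If $\nu = \int \nu_x \, d\kappa(x)$ for
a probability measure $\kappa$, where the $\nu_x$ have bounded mass and $\NR(\nu_x) \leq 1$, then
$\NR(\nu) \leq 1$. Let $\lambda = f\nu \in \mathcal{M}$, and let $(U,Z)$ have law
$f(z) \, d\nu_x(z) \, d\kappa(x)$. Then $Z$ has law $\lambda$. By the chain rule,
\[
  D(\lambda\|\nu) = D(\operatorname{law}(U)\|\kappa) + \E \, D(\lambda_U\|\nu_U)
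  \geq \E \, D(\lambda_U\|\nu_U).
\]
Also $\bar I_R(\lambda) \geq \E \, \bar I_R(\lambda_U)$ by \eqref{eq:concave}.
So the expression in \eqref{eq:N} is at most $0$.

(iii) By data processing, $D(\kappa * \lambda \| \kappa * \nu) \leq D(\lambda\|\nu)$.
Let $Z$ and $U$ be independent with laws $\lambda$ and $\kappa$, and let $Y$ be an observation of $Z+U$.
Then
\[
  I(Z+U;Y) = I(U;Y) + I(Z;Y \,|\, U) \leq I(U;Y \,|\, Z) + I(Z;Y \,|\, U).
\]
Thus $\bar I_R(\kappa * \lambda) \leq \bar I_R(\kappa) + \bar I_R(\lambda)$.
Finally, $\bar I_R(\kappa) \leq \tr(\Cov\kappa)/R$ by \eqref{eq:gauss}.

(iv) This follows from \eqref{eq:lip}, since $D(g_*\lambda\|g_*\nu) = D(\lambda\|\nu)$ and
$I_{g_*\lambda}(\Theta) = I_\lambda(g^T\Theta g)$.
\end{proof}

\subsection{Symplectic Jacobians}\label{app:sympl}

\begin{proof}[Proof of Lemma~\ref{lem:sympl}]
For any subspace $W$, we have $J_{W^\perp}(g) = |\det g| \, J_W(g^{-T})$. Take $W = \mathcal{J}E$
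and use $g^{-T}\mathcal{J} = \mathcal{J}g$. This gives $J_{E^\omega}(g) = J_E(g)$.

Let $E_0 = E \cap E^\omega$, and let $(v_i)$ be an orthonormal basis of $E \cap E_0^\perp$. The matrix
$(\omega(v_i,v_j))$ is invertible. Let $v_i'$ be the orthogonal projection of $gv_i$ onto
$(gE_0)^\perp$. Then $J_E(g)/J_{E_0}(g)$ is the volume of the parallelepiped spanned by the $v_i'$.
The square of this volume is at least $|\det(\omega(v_i',v_j'))|$, because $\|\mathcal{J}\| = 1$.
Since $gE_0$ is $\omega$-orthogonal to $gE$, we have $\omega(v_i',v_j') = \omega(v_i,v_j)$.
This does not depend on $g$.
\end{proof}

\end{document}
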